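# Longest common subsequences over large alphabets: the second-order term and Tracy–Widom fluctuations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Chvátal–Sankoff constant of a $k$-letter alphabet is $\gamma_k=2/(1+\sqrt k)+O(k^{-3/2+o(1)})$. We also prove that the longest common subsequence of two random words of length $n$ has Tracy–Widom fluctuations when $n^{1/2+\varepsilon}\le k=o(n^2)$. A simpler form of the argument gives $\gamma_k\le 2/\sqrt k-1/k$ for every $k$, and the missing half of a conjecture of Bukh and Dong.

## 1. Introduction

Let $x,y$ be independent uniform words of length $n$ over $[k]=\{1,\dots,k\}$, and let $L_{n,k}$ be the length of their longest common subsequence (LCS). Chvátal and Sankoff [CS] showed that $\gamma_k=\lim_n\mathbb EL_{n,k}/n$ exists.

A *chain* in a 0–1 matrix $M$ is a set of ones whose row and column indices both increase strictly. Let $L(M)$ be the largest size of a chain. Then $L_{n,k}=L(M)$ for the matrix $M_{uj}=\mathbf 1\{x_u=y_j\}$, whose entries are dependent. Let $B_{n,k}$ be the corresponding quantity for an $n\times n$ matrix of independent Bernoulli$(1/k)$ entries. This is the *Bernoulli matching model*.

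### Previous results

* Kiwi, Loebl and Matoušek [KLM] proved the Sankoff–Mainville conjecture $\gamma_k=(2+o(1))/\sqrt k$. To our knowledge this is still the best result for large $k$; see the account in [LRW].
* Arratia and Steele proposed the value $\gamma_k=2/(1+\sqrt k)$; see [St, MN]. Seppäläinen [Se] proved that this is the constant for $B_{n,k}$. Lueker [Lu] showed that it is not the value of $\gamma_2$.
* Majumdar and Nechaev [MN] found Tracy–Widom fluctuations for $B_{n,k}$; see also [PS]. They asserted on heuristic grounds that the same holds for $L_{n,k}$ as $k\to\infty$. If $k$ is so large that repeated letters can be discarded, this reduces to [BDJ]. We know of no such theorem for $k\le n$.
* Let $\gamma_{k,\varepsilon}$ be the limit of $\mathbb E\,\mathrm{LCS}/n$ for random words of lengths $n$ and $(1-\varepsilon)kn$. Bukh and Dong [BD] proved, for $\varepsilon$ small in terms of $k$, that
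$$1-\tfrac14(1+Ck^{-2/13})\varepsilon^2\le\gamma_{k,\varepsilon}\le1-\varepsilon^2/72 .$$
They conjectured that the true coefficient of $\varepsilon^2$ tends to $1/4$ as $k\to\infty$.

### New results

Throughout, $C$ and $c$ are positive absolute constants that may change from line to line.

**Theorem 1.** As $k\to\infty$,
$$\gamma_k=\frac{2}{1+\sqrt k}+O\Big(\frac{(\log k)^C}{k^{3/2}}\Big)=\frac2{\sqrt k}-\frac2k+O\Big(\frac{(\log k)^C}{k^{3/2}}\Big).$$

**Theorem 2.** There is $C$ such that if $n\to\infty$ and $\sqrt n(\log n)^C\le k=o(n^2)$, then
$$\frac{L_{n,k}-2n/(1+\sqrt k)}{n^{1/3}k^{-1/6}}$$
converges in law to the GUE Tracy–Widom distribution $F_2$.

Both follow from a comparison with the Bernoulli model.

**Theorem 3.** For all sufficiently large $k$, all $n\le k^4$ and all 1-Lipschitz $\phi$,
$$|\mathbb E\phi(L_{n,k})-\mathbb E\phi(B_{n,k})|\le(\log k)^C\big(nk^{-3/2}+n^{2/3}k^{-5/6}\big).$$

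The last result holds for every alphabet.

**Theorem 4.** Let $x$ be uniform in $[k]^m$, let $y\in[k]^n$ be any fixed word, and let $m\le kn$. Then
$$\mathbb E\,\mathrm{LCS}(x,y)\le2\sqrt{mn/k}-m/k.$$
In particular, for all $k$ and $0<\varepsilon<1$,
$$\gamma_k\le\frac2{\sqrt k}-\frac1k,\qquad \gamma_{k,\varepsilon}\le1-\big(1-\sqrt{1-\varepsilon}\big)^2\le1-\frac{\varepsilon^2}4 .$$

Together with the lower bound of [BD], this places every limit point of $(1-\gamma_{k,\varepsilon})/\varepsilon^2$, as $\varepsilon\to0$, in $[\frac14,\frac14+Ck^{-2/13}]$. So the conjectured value $1/4$ is correct. We do not prove that the limit in $\varepsilon$ exists for fixed $k$.

At $k=\sqrt n$, a correction of order $k^{-3/2}$ per letter would be as large as the fluctuations. This explains the threshold in Theorem 2. We do not prove that such a correction is present.

### Method

Imamura and Sasamoto [IS] study the whole trajectory of a tagged particle in the totally asymmetric simple exclusion process (TASEP). They encode it by a 0–1 matrix and apply the dual RSK correspondence, which turns it into the edge of a growing Young diagram with Schur weights. We apply this idea to a model that is not exactly solvable.

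We replace the rows of the matrix $\mathbf 1\{x_u=y_j\}$ by independent rows, one at a time and in order, as in Lindeberg's method. The rows already replaced enter only through one trajectory $F$, which dual RSK describes. The Schur weights imply that raising $F$ never makes it less likely. We deduce that $F+H$ has few near-maximisers for every function $H$, in particular for the function produced by the remaining dependent rows. This bounds the cost of replacing the next row.

**Conventions.** Put $p=1/k$. In Sections 3–5, $k$ is large, $n\le k^4$, and
$$\ell=\log k,\qquad h=\lceil\sqrt k\,\ell^{20}\rceil .$$
We write $X\lesssim Y$ for $X\le\ell^CY$. An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $O_D(k^{-D})$ for every $D$, uniformly in the other parameters. Polynomially many such events hold simultaneously w.o.p. Intervals of indices consist of integers.

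## 2. Adding one row

A *path* is a function $f$ with $f(0)=0$ whose steps $f(j)-f(j-1)$ are $0$ (*flat*) or $1$ (*up*). For an $m\times n$ matrix $M$, let $H_i(s)$ be the largest size of a chain in $(i,m]\times(s,n]$. Given a path $f$, put
$$v_i=\max_{0\le s\le n}\big(f(s)+H_i(s)\big),\qquad A_i=\{j\in[n]: f(j-1)+H_i(j)=v_i\}.$$
The value $v_{i-1}$ is the largest among $v_i$ and the numbers $f(j-1)+1+H_i(j)$ with $M_{ij}=1$. Since $f(j-1)+H_i(j)\le v_i$, we get
$$v_{i-1}=v_i+\mathbf 1\{M_{ij}=1\text{ for some }j\in A_i\}.\tag{1}$$

**Proposition 5.** Suppose $M$ has independent rows and $\mathbb EM_{ij}\le p$ for all $i,j$. Then $\mathbb EL(M)\le2\sqrt{pmn}$. If $pm\le n$, then $\mathbb EL(M)\le2\sqrt{pmn}-pm$.

*Proof.* If $pm\ge n$, use $L(M)\le n$. Otherwise put $\rho=\sqrt{pm/n}$, and let $f$ have i.i.d. Bernoulli$(\rho)$ steps, independent of $M$. These steps play the role of the "sources" of [CG].

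Condition on $H_i$. If $j\in A_i$, then step $j$ is flat and $j$ maximises $f+H_i$. Changing that step to an up-step makes $j$ the leftmost maximiser. The change is injective and multiplies the probability of $f$ by $\rho/(1-\rho)$. Hence
$$\frac{\rho}{1-\rho}\,\mathbb E|A_i|\le\sum_j\mathbb P(j\text{ is the leftmost maximiser of }f+H_i)\le1 .$$
Row $i$ is independent of $A_i$, so (1) gives $\mathbb E(v_{i-1}-v_i)\le p(1-\rho)/\rho$. Finally, $L(M)\le v_0$ and $\mathbb Ev_m=\rho n$. Therefore
$$\mathbb EL(M)\le\rho n+pm(1-\rho)/\rho=2\sqrt{pmn}-pm.\qquad\square$$

For fixed $y$, the matrix $\mathbf 1\{x_u=y_j\}$ satisfies these hypotheses. This proves **Theorem 4**.

## 3. The trajectory of the independent rows

Let $\omega$ be an $m\times\infty$ matrix of independent Bernoulli$(p)$ entries. Let $F(s)$ be the largest size of a chain in its first $s$ columns. Almost surely $F$ is a path with exactly $m$ up-steps, at positions $T_1<\dots<T_m$.

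Let $G(m,s)$ be the largest length of a sequence of ones in the first $s$ columns with strictly increasing rows and *weakly* increasing columns. Up to reversing the columns, this is the quantity in [IS, §4.1]. Put $U_a=\min\{s:G(m,s)\ge a\}$.

**Lemma 6.**

(a) The vectors $(T_a)_{a\le m}$ and $(U_a+a-1)_{a\le m}$ have the same law.

(b) If $f\le f'$ are paths with $m$ up-steps each, then $\mathbb P(F=f)\le\mathbb P(F=f')$.

*Proof.* (a) Add the rows one at a time. Set $T_0=0$ and $U_0=1$, and set $T_a=U_a=\infty$ while $a$ exceeds the number of rows.

A new row moves $T_a$ to the first one of that row in the old interval $(T_{a-1},T_a)$, if there is one. It moves $U_a$ in the same way, using $[U_{a-1},U_a)$. In each model the intervals are disjoint, so the moves are independent. When $T_a=U_a+a-1$ for all $a$, translation by $a-1$ maps the second interval onto the first. So the two Markov chains have the same transition rule.

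(b) We use the dual RSK correspondence as in [IS, §4.2–4.3], in its row-insertion form [Fu, Appendix A.4]. It is a bijection from $m\times K$ 0–1 matrices to pairs $(P,Q)$ of semistandard tableaux of conjugate shapes, with entries in $[K]$ and $[m]$ respectively. The tableau $P$ is obtained by row-inserting the column indices of the ones, row after row, reading each row in decreasing order.

By Schensted's theorem, the $a$th entry of the first row of $P$ is the least possible last letter of a weakly increasing subsequence of length $a$ in this word. That entry is $U_a$. For the first $K$ columns of $\omega$, a given tableau $P$ of shape $\mu$ has probability
$$(1-p)^{mK}\Big(\frac p{1-p}\Big)^{|\mu|}s_{\mu'}(1^m),$$
where the Schur function counts the choices of $Q$. This depends only on $\mu$.

By (a), the paths $f\le f'$ correspond to weakly increasing sequences $U\ge U'$ of length $m$. Take $K\ge U_m$. Replacing the first row $U$ by $U'$ keeps a tableau semistandard, keeps its shape, and is injective. So $U'$ is at least as likely as $U$. $\square$

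Part (b) is a discrete relative of the Gibbs property in [CH].

For the rest of this section assume
$$m\le n,\qquad\nu:=m/\sqrt k\ge\ell^{40},$$
and put $\rho_j=(\sqrt{pm/j}-p)/(1-p)$.

**Lemma 7.** Let $w$ be an integer with $r:=w/\sqrt k\in[\ell^{20},\nu^{2/3}]$. W.o.p., whenever $m/4\le j<j+w\le4m$,
$$|F(j+w)-F(j)-w\rho_j|\le C\ell\sqrt r.\tag{2}$$

The proof combines the stationary model [Se, BEGG], comparison of increments [CP], and the generating-function method of [Ra, EJS]. We give it because we need uniformity as $p\to0$.

*Proof.* For $\alpha,\beta\ge0$ define $\Lambda=\Lambda^{\alpha,\beta}$ as follows. The boundary values $\Lambda(0,\cdot)$ and $\Lambda(\cdot,0)$ are independent Bernoulli paths with up-probabilities $\alpha/(1+\alpha)$ and $\beta/(1+\beta)$. They are independent of $\omega$ and coupled monotonically in $\alpha$ and $\beta$. In the interior,
$$\Lambda(u,s)=\max\{\Lambda(u-1,s),\ \Lambda(u,s-1),\ \Lambda(u-1,s-1)+\omega_{us}\}.$$
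Then $F=\Lambda^{0,0}(m,\cdot)$ and $\Lambda^{\alpha,\beta}=\max(\Lambda^{\alpha,0},\Lambda^{0,\beta})$.

Each cell turns its incoming increments $\xi$ (in $s$) and $\zeta$ (in $u$) into
$$\xi'=(\max(\xi,\omega)-\zeta)^+,\qquad\zeta'=(\max(\zeta,\omega)-\xi)^+ .$$
By induction, the increments in $s$ increase with $\alpha$ and decrease with $\beta$. The rule fixes $(1,0)$ and $(0,1)$, sends $(1,1)$ to $(0,0)$, and sends $(0,0)$ to $(\omega,\omega)$. If $\alpha\beta=p$, it therefore preserves the product law with odds $\alpha,\beta$. In that case, going cell by cell, the increments along any row are i.i.d. with odds $\alpha$, and those along any column are i.i.d. with odds $\beta$.

Fix $j\in[m/4,4m]$ and let $\Psi(\theta)=j\log(1+e^\theta)-m\log(1+pe^{-\theta})$. We claim that
$$\mathbb E\exp\big[(\theta'-\theta)\,\Lambda^{e^\theta,\,pe^{-\theta'}}(m,j)\big]=e^{\Psi(\theta')-\Psi(\theta)}.\tag{3}$$
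Write $\Lambda(m,j)$ as $\Lambda(0,j)$ plus the increments along column $j$. The first term tilts the boundary odds from $e^\theta$ to $e^{\theta'}$ and gives the factor $((1+e^{\theta'})/(1+e^\theta))^j$. After tilting, $\alpha\beta=p$. So the column increments give the factor $((1+pe^{-\theta})/(1+pe^{-\theta'}))^m$. This proves (3).

With $\alpha=e^\theta$ and $\beta=p/\alpha$,
$$\Psi''=\frac{j\alpha}{(1+\alpha)^2}-\frac{m\beta}{(1+\beta)^2},\qquad\Psi'''=\frac{j\alpha(1-\alpha)}{(1+\alpha)^3}+\frac{m\beta(1-\beta)}{(1+\beta)^3}.$$
Thus $\Psi''$ vanishes at $\theta_j=\log(\rho_j/(1-\rho_j))$, and $\Psi'''\ge c\nu$ within distance $1$ of $\theta_j$.

Put $\eta=\ell\nu^{-1/3}$, $\alpha_a=e^{\theta_j+a\eta}$ and $\beta_a=p/\alpha_a$. In this paragraph evaluate every $\Lambda$ at $(m,j)$. If $\Lambda^{0,\beta_2}>\Lambda^{\alpha_2,0}$, then
$$\Lambda^{\alpha_2,\beta_1}=\Lambda^{0,\beta_1}\le\Lambda^{\alpha_0,\beta_1}.$$
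By Cauchy–Schwarz and (3), this has probability at most
$$\mathbb Ee^{\frac\eta2(\Lambda^{\alpha_0,\beta_1}-\Lambda^{\alpha_2,\beta_1})}\le e^{-\frac12[\Psi(\theta_j)-2\Psi(\theta_j+\eta)+\Psi(\theta_j+2\eta)]}\le e^{-c\ell^3}.$$
Similarly, $\Lambda^{\alpha_{-2},0}>\Lambda^{0,\beta_{-2}}$ implies $\Lambda^{\alpha_{-1},\beta_{-2}}\le\Lambda^{\alpha_{-1},\beta_0}$. This has probability at most
$$e^{\frac12[\Psi(\theta_j)-2\Psi(\theta_j-\eta)+\Psi(\theta_j-2\eta)]}\le e^{-c\ell^3}.$$

Let $\Delta$ denote the increment from $(m,j)$ to $(m,j+w)$. By the first estimate, w.o.p.
$$\Delta F\le\Delta\Lambda^{\alpha_2,0}\le\Delta\Lambda^{\alpha_2,\beta_2}.$$
By the second estimate, with the parameters defined at $j+w$ instead of $j$, w.o.p.
$$\Delta F\ge\Delta\Lambda^{0,\beta_{-2}}\ge\Delta\Lambda^{\alpha_{-2},\beta_{-2}}.$$
Both bounds are binomial variables with mean $w\rho_j+O(r\eta+r^2/\nu)=w\rho_j+O(\ell\sqrt r)$. Since $w\rho_j\asymp r$, Chernoff's bound gives (2). $\square$

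The next lemma is the main use of the Schur structure.

**Lemma 8.** Let $H:[0,n]\to[0,n]$ be any deterministic integer-valued function. Put
$$N=\{s\in[0,n]:F(s)+H(s)\ge\max(F+H)-20\},\qquad J=[m/3,3m].$$

(a) W.o.p. $N\cap J$ is covered by $\ell^3$ intervals of length $h$.

(b) $\mathbb P(N\subset J,\ \operatorname{diam}N>4k^{3/2})\lesssim k^{-1/2}+\nu^{-1/3}$.

*Proof.* Take $w$ and $r$ as in Lemma 7. Call a path *regular* if it has $m$ up-steps and satisfies (2) for all the indicated $j$. Let $I_b=(bw,(b+1)w]$ and $\hat I_b=I_{b-1}\cup I_b\cup I_{b+1}$. We consider only indices $b$ for which $I_b$ meets $J$.

A *$(b,t)$-bump* changes $t$ flat steps in $I_{b-1}$ into up-steps and $t$ up-steps in $I_{b+1}$ into flat steps. The resulting path $f'$ satisfies $0\le f'-f\le t$. The difference equals $t$ on $I_b$ and $0$ outside $\hat I_b$.

Let $f$ be regular, with $K_\pm$ up-steps in $I_{b\pm1}$. By (2), $K_\pm\asymp r$ and $|K_+-K_-|\le C\ell\sqrt r$. The path $f$ has $\binom{w-K_-}t\binom{K_+}t$ different $(b,t)$-bumps. Each resulting path arises from at most $\binom{K_-+t}t\binom{w-K_++t}t$ paths, all with the same $K_\pm$. For $1\le t\le t_0:=\lfloor\sqrt r/\ell^2\rfloor$, the ratio of the second number to the first is at most
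$$\Big(\frac{K_-+t}{K_+-t}\cdot\frac{w-K_++t}{w-K_--t}\Big)^t\le e^{Ct\ell/\sqrt r}\le2.$$

Fix such a $t$ and $q$ indices $b$ whose sets $\hat I_b$ are disjoint. Let $\mathcal E$ be a set of regular paths. Let $\mathcal E'$ be the set of all paths obtained from $\mathcal E$ by making a $(b,t)$-bump at each of these indices. Double counting and Lemma 6(b) give
$$\mathbb P(F\in\mathcal E)\le2^q\,\mathbb P(F\in\mathcal E').\tag{4}$$

(a) Take $w=h$, $t=21$ and $q=\lceil\ell^2\rceil$. Fix a residue class modulo 3, and let $Y$ count the indices $b$ in that class for which $I_b$ meets $N$. For a $q$-set $\mathcal B$ of indices in the class and $v\in[0,2n]$, let $\mathcal E_{\mathcal B,v}$ consist of the regular paths for which $\max(f+H)=v$ and $N$ meets $I_b$ for every $b\in\mathcal B$.

After the bumps, $\mathcal B$ is exactly the set of indices $b$ in the class for which $f'+H$ exceeds $v$ somewhere on $\hat I_b$. So for fixed $v$ the sets $\mathcal E'_{\mathcal B,v}$ are disjoint. Summing (4) gives
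$$\mathbb E\Big[\binom Yq\mathbf 1\{F\text{ regular}\}\Big]\le(2n+1)2^q .$$
Since $\binom{4q}q\ge4^q$, we have $Y<4q$ w.o.p. This proves (a).

(b) Take $w=\lfloor\sqrt k\min(k,\nu^{2/3})\rfloor$. Let $\mathcal E_b$ consist of the regular paths for which the leftmost maximiser of $f+H$ lies in $I_b$ and $N\not\subset\hat I_b$. These sets cover the event in (b) when $F$ is regular.

Let $f'$ be a $(b,t)$-bump of some $f\in\mathcal E_b$. All maximisers of $f'+H$ lie in $\hat I_b$, so $f'$ determines $b$ up to 3 choices. The maximum of $f'+H$ exceeds its maximum outside $\hat I_b$ by an amount in $[t,t+20]$. So $f'$ and $b$ determine $t$ up to 21 choices. Summing (4) over $b$ and $t\le t_0$ gives
$$t_0\sum_b\mathbb P(F\in\mathcal E_b)\le126.$$
Since $1/t_0\lesssim k^{-1/2}+\nu^{-1/3}$, this proves (b). $\square$

## 4. The geometry of near-optimal chains

Take $\omega,x,y$ independent. For $0\le i\le n$, define the $n\times n$ hybrid matrix
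$$M^{(i)}_{uj}=\begin{cases}\omega_{uj},&u\le i,\\ \mathbf 1\{x_u=y_j\},&u>i.\end{cases}$$
A *line* is a row or a column. Changing a matrix within one line changes $L$ of every submatrix by at most 1.

Put $E(a,b)=\ell^{-4}\sqrt p\,(a+b+h)$, which is at least $\ell^{16}$. Call a matrix $Z$ *typical* if every $a\times b$ rectangle $R$ satisfies
$$L(Z|_R)\le2\sqrt{pab}+E(a,b),$$
and also $L(Z|_R)\ge2\sqrt{pab}-E(a,b)$ when $1/2\le a/b\le2$.

**Lemma 9.** W.o.p. every matrix that differs from $M^{(i)}$ in at most four lines is typical.

*Proof.* We use the tools of [KLM]. Write $L_R=L(M^{(i)}|_R)$. Proposition 5, applied conditionally on $y$, gives $\mathbb EL_R\le2\sqrt{pab}$.

The variable $L_R$ is 1-Lipschitz in the independent letters and entries of $\omega$. The event $L_R\ge t$ is certified by at most $2t$ of them. Talagrand's inequality [JLR, Theorem 2.29] therefore gives, w.o.p.,
$$|L_R-\mathbb EL_R|\le C\ell\big(\sqrt{\mathbb EL_R}+\ell\big)\le E(a,b)/4 .$$

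It remains to show that $\mathbb EL_R\ge2\sqrt{pab}-E(a,b)/4$ when $1/2\le a/b\le2$. This is trivial if $a+b\le\sqrt k\,\ell^{15}$. Otherwise place $q=\lfloor(a+b)/(\sqrt k\,\ell^{10})\rfloor$ boxes of size $a'\times b'=\lfloor a/q\rfloor\times\lfloor b/q\rfloor$ along the diagonal of $R$.

The entries of $M^{(i)}$ are pairwise independent. So the number of ones in a box has mean $\lambda=pa'b'\asymp\ell^{20}$ and variance at most $\lambda$. The expected number of ones sharing a line of the box with another one is at most $\lambda p(a'+b')\le1$. Thus the number $X$ of remaining ones satisfies $\mathbb E|X-\lambda|\le\sqrt\lambda+1$, and hence $\mathbb E\sqrt X\ge\sqrt\lambda-2$.

The law of the box is invariant under column permutations. So, given $X$, these ones form a uniform permutation. By [BDJ], its longest increasing subsequence has mean at least $2\sqrt X-CX^{1/6}$. Adding over the boxes,
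$$\mathbb EL_R\ge q\big(2\sqrt\lambda-C\lambda^{1/6}\big)\ge2\sqrt{pab}\,(1-C\ell^{-6}).\qquad\square$$

A *route* for a chain $\pi$ is a coordinatewise nondecreasing nearest-neighbour lattice path from $(0,0)$ to $(n,n)$ that passes through all points of $\pi$.

**Lemma 10.** Let $Z$ be typical and let $\pi$ be a chain with $|\pi|\ge L(Z)-20$. If a segment of a route for $\pi$ has displacement $(a,b)$, then
$$a\le2b+2h,\qquad b\le2a+2h.\tag{5}$$
Moreover, any $w$ consecutive rows, or $w$ consecutive columns, contain at most $C\sqrt p\,(w+h)$ points of $\pi$.

*Proof.* For a segment $\Gamma$ from $z$ to $z'$, let $\pi(\Gamma)$ count the points of $\pi$ on $\Gamma\setminus\{z\}$. Let $L(\Gamma)$ be the largest size of a chain in $(z_1,z_1']\times(z_2,z_2']$. Then
$$L(\Gamma)-22\le\pi(\Gamma)\le L(\Gamma)+2.\tag{6}$$
The upper bound holds because at most two points of $\pi$ share a line with $z$. For the lower bound, replace the part of $\pi$ on $\Gamma\setminus\{z\}$ by an optimal chain in the rectangle, and delete the at most two later points that share a line with $z'$.

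Let $\lambda=a+b$ and $\tau=(a-b)/\lambda$. Then $2\sqrt{ab}=\lambda\psi(\tau)$, where $\psi(\tau)=\sqrt{1-\tau^2}$. Suppose $\lambda\ge h$ and $|\tau|\le1/3$. Cut $\Gamma$ into two halves whose lengths differ by at most 1, with parameters $(\lambda_1,\tau_1)$ and $(\lambda_2,\tau_2)$. Since $\pi(\cdot)$ is additive, (6) and typicality give
$$\lambda\psi(\tau)\le\lambda_1\psi(\tau_1)+\lambda_2\psi(\tau_2)+C\ell^{-4}\lambda .$$
We have $\lambda\tau=\lambda_1\tau_1+\lambda_2\tau_2$ and $\psi''\le-1$. Hence $|\tau_1-\tau|$ and $|\tau_2-\tau|$ are at most $C\ell^{-2}$.

Start with the whole route, for which $\tau=0$, and bisect until all pieces are shorter than $h$. There are $O(\ell)$ generations. By induction every piece has $|\tau|\le C/\ell\le1/3$, so its aspect ratio lies in $[1/2,2]$. Any segment consists of whole pieces and at most two partial ones, which gives (5). The last assertion follows from (5), (6) and typicality. $\square$

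## 5. Proof of Theorem 3

Let
$$D_i=\mathbb E\phi(L(M^{(i-1)}))-\mathbb E\phi(L(M^{(i)})),\qquad\delta_i=k^{-1/2}+k^{1/6}i^{-1/3}.$$
We prove that
$$|D_i|\lesssim p\,\delta_i .\tag{7}$$
Summing (7) over $1\le i\le n$ gives Theorem 3.

### 5.1 Notation and preliminary bounds

Fix $i$, and let $M$ be $M^{(i)}$ with row $i$ set to zero. Let $F$ be the path of Section 3 for the first $m=i-1$ rows, with $F=0$ if $i=1$.

A *modification* is a matrix $Z$ that agrees with $M$ in rows $\le i$ and differs from it in at most three lines. Let $H_Z(s)$ be the largest size of a chain of $Z$ in $(i,n]\times(s,n]$. Then $L(Z)=\max(F+H_Z)$. Define
$$N_d(Z)=\{s:F(s)+H_Z(s)\ge L(Z)-d\},$$
$$A(Z)=\{j:F(j-1)+H_Z(j)=L(Z)\}\subset N_0(Z),$$
and put $N=N_{20}(M)$. If two modifications $Z,Z'$ differ in at most $a$ lines, then $N_d(Z)\subset N_{d+2a}(Z')$. In particular,
$$N_2(M)\subset N_8(Z)\subset N\quad\text{for every modification }Z.\tag{8}$$

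For a set $J$ of at most three columns, let $M^J$ be $M$ with the entries in these columns and in rows $>i$ set to zero. We write $M^j$ for $M^{\{j\}}$. The letters $(y_j)_{j\in J}$ are independent of $M^J$ and all the other letters.

Fix a total order $\succ$ on the subsets of $[n]^2$ in which sets of larger size are higher. Let $\pi(Z)$ be the highest chain of $Z$. Then:
$$\text{if }Z\le Z'\text{ entrywise and }\pi(Z')\text{ is a chain of }Z,\text{ then }\pi(Z)=\pi(Z').\tag{9}$$
Let $\mathcal C(Z)$ be the set of columns used by $\pi(Z)$ in rows $>i$. Finally, let $R=(i,\,i+10k^{3/2}]\cap[n]$.

**Lemma 11.** We have $\mathbb P(\operatorname{diam}N>4k^{3/2})\lesssim\delta_i$. Moreover, w.o.p. the following hold for all modifications $Z$.

(i) $|N|\lesssim\sqrt k$ and $|\mathcal C(Z)\cap N|\lesssim1$.

(ii) $\pi(Z)$ uses at most $Ck$ rows of $R$, and no letter occurs more than $20\sqrt k$ times in $(x_u)_{u\in R}$.

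(iii) If $\pi(M)$ contains a point $(u,j)$ with $u>i+10k^{3/2}$ and $j\in N_2(M)$, then $\operatorname{diam}N_2(M)>4k^{3/2}$.

*Proof.* By Lemma 9, w.o.p. all modifications are typical. For $s\in N$, there is a chain of size $F(s)+H_M(s)\ge L(M)-20$ with a route through $(i,s)$. So (5) gives $i/2-h\le s\le2i+2h$.

If $m<\sqrt k\,\ell^{40}$, it follows that $N\subset[0,3\sqrt k\,\ell^{40}]$. Otherwise $N\subset[m/3,3m]$, and Lemma 8 applies conditionally on $H_M$, which is independent of $F$. In both cases the diameter bound holds, and w.o.p. $N$ is covered by $\ell^C$ intervals of length $h$.

Lemma 10 now gives (i) and the first part of (ii). The second part of (ii) is Chernoff's bound.

For (iii), a route for $\pi(M)$ passes through some point $(i,s)$. At most one point of $\pi(M)$ lies in column $s$, so $s\in N_1(M)$. By (5), $j-s\ge5k^{3/2}-h>4k^{3/2}$. $\square$

All random variables below are bounded by a fixed power of $k$. The failure of (i)–(iii) therefore contributes $O(k^{-10})$ to each expectation, and we omit this term.

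### 5.2 Reduction to pairs of columns

Let $g(t)=\phi(t+1)-\phi(t)$, so $|g|\le1$, and write $A=A(M)$. Let $y(A)=\{y_j:j\in A\}$. Apply (1) to the two versions of row $i$, conditionally on $M$ and $y$. This gives
$$D_i=\mathbb E\Big[g(L(M))\Big(p\,|y(A)|-1+(1-p)^{|A|}\Big)\Big].$$

Let $Y_a$ count the $a$-subsets of $A$ on which $y$ is constant. The Bonferroni inequalities give
$$|y(A)|=|A|-Y_2+O(Y_3),\qquad1-(1-p)^{|A|}=p|A|-p^2\binom{|A|}2+O(p^3|A|^3).$$
By (8) and independence,
$$\mathbb EY_3\le\sum_{|J|=3}p^2\,\mathbb P\big(J\subset N_8(M^J)\big)\le p^2\,\mathbb E|N|^3\lesssim k^{-1/2}.$$
Hence $|D_i|\lesssim p|\Sigma|+k^{-3/2}$, where
$$\Sigma=\sum_{j<j'}\mathbb E\Big[g(L(M))\,\mathbf 1\{j,j'\in A(M)\}\,\big(\mathbf 1\{y_j=y_{j'}\}-p\big)\Big].$$

If $M$ is replaced by $M^j$ in the term indexed by $(j,j')$, that term vanishes, because $y_j$ is independent of $(M^j,y_{j'})$.

Now $H_{M^j}(s)=H_M(s)$ for $s\ge j$. So the replacement changes the integrand only if $L(M^j)\ne L(M)$, and this forces $j\in\mathcal C(M)$. Also, both integrands vanish unless $j,j'\in N_2(M)$. Therefore
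$$|\Sigma|\le2p\,\mathbb E\big[|\mathcal C(M)\cap N|\,|N|\big]+2\,\mathbb EX,\tag{10}$$
where $X$ counts the pairs $j<j'$ such that
$$j,j'\in N_2(M),\qquad j\in\mathcal C(M),\qquad y_j=y_{j'} .$$
The first term in (10) is $\lesssim k^{-1/2}$ by (i). It remains to prove $\mathbb EX\lesssim\delta_i$.

### 5.3 Bounding $\mathbb EX$

Write $X=X_1+X_2+X_3$ according to the following three cases.

**Case 1: $j'\notin\mathcal C(M)$.** By (9), $\pi(M^{j'})=\pi(M)$. Thus $j\in\mathcal C(M^{j'})$ and $j,j'\in N_8(M^{j'})$. Given $M^{j'}$ and $y_j$, the event $y_{j'}=y_j$ has probability $p$. So (8) and (i) give
$$\mathbb EX_1\le p\,\mathbb E\sum_{j'\in N\cap[n]}|\mathcal C(M^{j'})\cap N|\lesssim k^{-1/2}.$$

**Case 2: $\pi(M)$ contains $(u,j')$ with $u>i+10k^{3/2}$.** By (iii) and (8), the set $N_8(M^{\{j,j'\}})$ contains $j,j'$ and has diameter greater than $4k^{3/2}$. This event is independent of $\{y_j=y_{j'}\}$. Hence, by (8) and Lemma 11,
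$$\mathbb EX_2\le p\,\mathbb E\big[|N|^2\,\mathbf 1\{\operatorname{diam}N>4k^{3/2}\}\big]\lesssim\delta_i .$$

**Case 3: $\pi(M)$ contains $(u,j')$ with $u\in R$.** For any site $e=(u,j')$ with $u\in R$, define $Z_e$ from $M^{j'}$ by setting row $u$ to zero and then putting a one at $e$. This is a modification, and it depends on neither $x_u$ nor $y_{j'}$.

If $e\in\pi(M)$, then $\pi(Z_e)=\pi(M)$ by (9). So a pair counted in this case satisfies
$$e\in\pi(Z_e),\qquad j\in\mathcal C(Z_e),\qquad j,j'\in N_8(Z_e),\qquad x_u=y_{j'}=y_j .$$
Given $Z_e$ and $y_j$, the last condition has probability $p^2$. Also $N_8(Z_e)\subset N_{10}(M^{j'})\subset N$. Put
$$V_{j'}=\{u\in R:(u,j')\in\pi(Z_{(u,j')})\}.$$
Summing over $j$ by means of (i), we get
$$\mathbb EX_3\lesssim p^2\sum_{j'}\mathbb E\big[\mathbf 1\{j'\in N_{10}(M^{j'})\}\,|V_{j'}|\big].\tag{11}$$

Let $M^{j'\to a}$ be the matrix $M$ with the letter $y_{j'}$ set to $a$, and let
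$$S_{j'}=\{a\in[k]:j'\in\mathcal C(M^{j'\to a})\}.$$
Suppose $u\in V_{j'}$ and $\pi(M^{j'})$ does not use row $u$. Then $\pi(M^{j'})$ is a chain of $Z_e$ that avoids $e=(u,j')$. Since $Z_e\le M^{j'\to x_u}$,
$$\pi(M^{j'\to x_u})\succeq\pi(Z_e)\succ\pi(M^{j'}).$$
So $\pi(M^{j'\to x_u})$ is not a chain of $M^{j'}$, which means that $x_u\in S_{j'}$. By (ii), it follows that
$$|V_{j'}|\le Ck+20\sqrt k\,|S_{j'}|.\tag{12}$$

The pair $(M^{j'},S_{j'})$ is independent of $y_{j'}$, and $y_{j'}\in S_{j'}$ exactly when $j'\in\mathcal C(M)$. Therefore
$$\sum_{j'}\mathbb E\big[\mathbf 1\{j'\in N_{10}(M^{j'})\}|S_{j'}|\big]=k\sum_{j'}\mathbb P\big(j'\in N_{10}(M^{j'})\cap\mathcal C(M)\big)\le k\,\mathbb E|\mathcal C(M)\cap N|\lesssim k.$$
Inserting this and (12) into (11) gives
$$\mathbb EX_3\lesssim p^2\big(k\,\mathbb E|N|+k^{3/2}\big)\lesssim k^{-1/2}.$$

The three cases give $\mathbb EX\lesssim\delta_i$. This proves (7) and Theorem 3. $\square$

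## 6. Proofs of Theorems 1 and 2

We need the known Tracy–Widom limit for $B_{n,k}$ in a form that allows $k\to\infty$. Put $\sigma=n^{1/3}k^{-1/6}$.

**Lemma 12.** If $k\to\infty$ and $\sigma\to\infty$, then $(B_{n,k}-2n/(1+\sqrt k))/\sigma$ converges in law to $F_2$.

*Proof.* Let $G^*(a,b)$ be the last-passage time across an $a\times b$ array of i.i.d. weights that take the value $t\ge0$ with probability $(1-p)p^t$.

Consider the parallel-update TASEP with step initial condition and stay probability $p$. The displacement of particle $b$ at time $n+b-1$ has the law of $n-G(n,b)$ [IS, §4.1]. The time of its $a$th jump has the law of $a+b-1+G^*(a,b)$ [Jo; IS, §6.2]. Hence, for integers $0\le t<n$,
$$\mathbb P(G(n,b)\le t)=\mathbb P(G^*(n-t,b)\le t).$$
With Lemma 6(a), this gives the known identity (compare [MN, PS])
$$\mathbb P(B_{n,k}\le t)=\mathbb P(U_{t+1}>n-t)=\mathbb P(G^*(n-t,n-t)\le t).\tag{13}$$

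By [DNV, Theorem 1.1], if $p\to0$ and $a^2p\to\infty$, then
$$\frac{G^*(a,a)-2a\sqrt p/(1-\sqrt p)}{(a\sqrt p)^{1/3}}$$
converges in law to $F_2$. For fixed real $z$, take $t=\lfloor2n/(1+\sqrt k)+z\sigma\rfloor$ and $a=n-t$. Then $a\sim n$, and
$$t-\frac{2a\sqrt p}{1-\sqrt p}=\frac{(1+\sqrt p)\,t-2n\sqrt p}{1-\sqrt p}=(z+o(1))\sigma .$$
So (13) tends to $F_2(z)$. $\square$

**Proof of Theorem 2.** The hypotheses give $k\to\infty$, $\sigma\to\infty$ and $n\le k^4$. By Theorem 3, the Wasserstein distance between $L_{n,k}/\sigma$ and $B_{n,k}/\sigma$ is at most
$$(\log k)^C\big[(n/k^2)^{2/3}+(n/k^2)^{1/3}\big].$$
Since $\log k\le2\log n$, this tends to zero if the constant in Theorem 2 is large enough. Lemma 12 completes the proof. $\square$

**Proof of Theorem 1.** Take $n=k^4$. Alexander [Al] proved that
$$0\le\gamma_kn-\mathbb EL_{n,k}\le C\sqrt{n\log n},$$
with $C$ independent of the alphabet. The Efron–Stein inequality, applied to the rows, gives $\operatorname{Var}B_{n,k}\le n$. With Lemma 12, this yields $\mathbb EB_{n,k}=2n/(1+\sqrt k)+O(\sqrt n)$. Theorem 3 with $\phi(t)=t$ now gives
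$$\Big|\gamma_k-\frac2{1+\sqrt k}\Big|\le(\log k)^C\big(k^{-3/2}+k^{-13/6}\big)+Ck^{-2}\sqrt{\log k}.\qquad\square$$
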